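\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Pp{\mathbb{P}}
\newcommand\T{\mathbb{T}}
\newcommand\Fb{\overline{\mathbb{F}}_p}
\newcommand\Oo{\mathcal{O}}
\newcommand\A{\mathcal{A}}
\newcommand\M{\mathcal{M}}
\newcommand\mm{\mathfrak{m}}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Degree bounds for the $p$-adic 17th problem]{Doubly exponential degree bounds for the $p$-adic Hilbert's 17th problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
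We prove an effective form of Kochen's $p$-adic analogue of Hilbert's 17th problem. A rational function of degree $d$ in $n$ variables that takes only integral values on $\Q_p^n$ has a representation in the Kochen ring in which the number of Kochen operators and all degrees are at most $(pd)^{2^{O(n)}}$. The bound does not depend on the coefficients. The result extends to integrality constraints and to all $p$-adically closed fields. We also prove a bound of the same shape for the $p$-adic Nullstellensatz.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $K$ is a field of characteristic zero with a discrete valuation $v$, valuation ring $\Oo$, uniformizer $\pi$, and a finite residue field of order $q$ and characteristic $p$.
The main examples are $\Q_p$ and $\Q$.
We write $X=(X_1,\ldots,X_n)$ with $n\ge1$.

Artin \cite{Art27} solved Hilbert's 17th problem by showing that a nonnegative real polynomial is a sum of squares of rational functions.
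Kochen \cite{Koc69} found the $p$-adic counterpart, in which integrality replaces nonnegativity and the operator
\[
\gamma(T):=\frac1\pi\cdot\frac{T^q-T}{(T^q-T)^2-1}
\]
replaces the square.
In the form due to Roquette \cite{Roq71}, the theorem says that $f\in K(X)$ takes only integral values on $K^n$ if and only if
\begin{equation}\label{kochen-form}
f=\frac{G(\gamma(r_1),\ldots,\gamma(r_l))}{1+\pi H(\gamma(r_1),\ldots,\gamma(r_l))}
\end{equation}
for some $r_1,\ldots,r_l\in K(X)$ and some polynomials $G,H$ over $\Oo$.
Jarden and Roquette \cite{JR80} have proved the corresponding Nullstellensatz.
The standard account is \cite{PR84}, and \cite{CU26} contains a recent extension of the Nullstellensatz to perfect large fields.

The quantitative problem asks for bounds on $l$ and on the degrees in \eqref{kochen-form} in terms of $n$ and $\deg f$.
The classical proofs use Zorn's lemma and model completeness.
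Compactness shows that a bound exists, and the decidability of $p$-adic fields makes it recursive, but this says nothing about its growth.
For the real problem, Lombardi, Perrucci, and Roy \cite{LPR20} have obtained an elementary bound, a tower of five exponentials.
For algebraically closed valued fields, Coste, Lombardi, and Roy \cite{CLR01} have given a constructive Positivstellensatz.
Anscombe, Dittmann, and Fehm \cite{ADF20} have proved an inexplicit uniform bound for representations of elements of number fields by the Kochen operator.
To our knowledge, no elementary bound has been known for Kochen's theorem itself.

In this paper, we give a bound that is polynomial in $\deg f$ for fixed $K$ and $n$, and doubly exponential in $n$ (Theorem~\ref{main}).
It allows side conditions $h_j\in\Oo$, and it holds over every $p$-adically closed field (Corollary~\ref{closed}).

We do not follow the growth of identities through a quantifier elimination.
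Instead, we construct a short list of test functions $r_i$ such that $f$ is integral at every point of $\mathbb{C}_p^n$ where all $\gamma(r_i)$ are integral.
The identity then comes from a single projection (Lemma~\ref{certificate}).
To show that the list suffices, we move a point of $\mathbb{C}_p^n$ that passes the tests to a point of $K^n$ in two steps.
The first step makes the values of finitely many polynomials nearly rational (Proposition~\ref{tests}).
The second step makes the point itself rational (Proposition~\ref{rounding}).

The second step combines the projection of Collins \cite{Col75} and the use of successive derivatives, as in Thom's lemma and in Cohen's decision procedure \cite{Coh69}, with estimates of Ax \cite{Ax70} and of Dwork, Robba, and van der Poorten \cite{DR79,DP92}.
The first step is a quantitative form of the invariance of initial degenerations under subtori in tropical geometry \cite[Chapters 2 and 3]{MS15}.
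Its main point is that the number of tests does not depend on the valuations of the coefficients.

The final section applies the same two steps to bound the exponent and the degrees in the $p$-adic Nullstellensatz (Theorem~\ref{nullstellensatz}).

\section{Integral points}
In this section, we fix the notation and prove three lemmas about points with coordinates in $\mathbb{C}_p$.

Let $\hat K$ be the completion of $K$, and put $\delta:=[\hat K:\Q_p]$.
We normalize $v(\pi)=1$ and put $e:=v(p)$, so that $q^e=p^\delta$.
Let $C=\mathbb{C}_p$ be the completed algebraic closure of $\hat K$.
It has valuation ring $\Oo_C$, maximal ideal $\mm$, and residue field $\Fb$.
Elements of $\Oo_C$ are called \emph{integral}.
The degree of a rational function is the larger of the degrees of its numerator and denominator in lowest terms.
The degree of an algebraic set is the sum of the degrees of its irreducible components.
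All constants implied by $O(\cdot)$ are absolute.

We use repeatedly that a nonempty Zariski open subset of an irreducible variety over $C$ is dense in the valuation topology.
The same holds for Zariski open subsets of $K^n$.

\begin{definition}
Let $u_i=A_i/A_0$ for $1\le i\le s$, where $A_0,\ldots,A_s\in C[X]$ have degree at most $D\ge1$ and $A_0\ne0$.
We say that $u=(u_1,\ldots,u_s)$ has \emph{joint degree at most $D$}.
An \emph{integral point} of $u$ is a point $a\in C^n$ with $A_0(a)\ne0$ and $u(a)\in\Oo_C^s$.
\end{definition}

The following lemma is an effective special case of the Positivstellensatz for valued fields in \cite[Section 4]{CLR01}.
Its proof uses a linear projection, as in Jelonek's effective Nullstellensatz \cite{Jel05}.

\begin{lemma}\label{certificate}
Let $u=(u_1,\ldots,u_s)$ have joint degree at most $D$. The following statements hold:
\begin{enumerate}
\item There is an algebraic set $Z\subseteq\Fb^{\,s}$ of dimension at most $n$ and degree at most $D^n$ that contains the reduction of $u(a)$ for every integral point $a$.
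\item If $u$ has no integral point, then $1=H(u)$ for some $H\in\mm[Y_1,\ldots,Y_s]$ of degree at most $D^n$.
\item If moreover $u_1,\ldots,u_s\in K(X)$, then we can take $H\in\pi\Oo[Y_1,\ldots,Y_s]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V\subseteq\Pp^s_C$ be the closure of the image of $(A_0:\cdots:A_s)$.
It is irreducible of some dimension $\rho\le n$, and $\deg V\le D^n$ by B\'ezout's theorem.
Its closure over $\Oo_C$ is flat.
Hence the special fibre $\overline V$ has the same Hilbert polynomial as $V$, and it has pure dimension $\rho$ \cite[Tag 0B2J]{Sta}.
\begin{enumerate}
\item Take the part of $\overline V$ where $Y_0\ne0$.
\item Choose linear forms $\ell_0,\ldots,\ell_\rho$ in $Y_1,\ldots,Y_s$ over $\Oo_C$ whose reductions have no common zero on $\overline V\cap\{Y_0=0\}$.
Let $y\in V(C)$, scaled so that $\min_iv(y_i)=0$.
The condition $v(y_0)=0$ is open and fails on a dense subset of $V(C)$.
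Hence $y_0\in\mm$, and so some $\ell_j(y)$ is a unit.
Thus $(Y_0:\ell_0:\cdots:\ell_\rho)$ is a finite morphism from $V$ onto a hypersurface in $\Pp^{\rho+1}$ of degree at most $D^n$.
The affine equation $P$ of this hypersurface has no zero in $\Oo_C^{\rho+1}$.

Scale $P$ so that it has integral coefficients and nonzero reduction.
If the reduction were not constant, it would be nonconstant on some line, and the Newton polygon of $P$ on a lift of this line would give an integral zero.
So the reduction is a nonzero constant, and $P(\ell_0(u),\ldots,\ell_\rho(u))=0$ gives the identity.
\item Let $W\subseteq K(X)$ be the $\Oo$-module spanned by the monomials in $u$ of degree at most $D^n$.
It is free of finite rank.
If $1\notin\pi W$, then some linear form $W\to\Oo$ sends $1$ to $1$.
This form extends to the $C$-span of $W$, because $K(X)$ and $C$ are linearly disjoint over $K$.
Applying it to the identity in (2) gives $1\in\mm$, a contradiction.\qedhere
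\end{enumerate}
\end{proof}

The next lemma adapts the count of zero patterns by R\'onyai, Babai, and Ganapathy \cite{RBG01}.
See \cite{BP21} for the order of growth in $m$ for general definable families.

\begin{lemma}\label{patterns}
Let $g_1,\ldots,g_m\in C(X)$ have degree at most $D$.
As $a$ ranges over the points where they are all defined, the set $\{i:g_i(a)\in\Oo_C\}$ takes at most $(mD+1)^n$ values.
\end{lemma}
\begin{proof}
Write $g_i=A_i/B_i$ in lowest terms, and let the points $a_j$ realize the distinct sets $I_j$.
Choose $\theta\in\mm\setminus\{0\}$ such that $v(\theta g_i(a_j))<0$ whenever $i\notin I_j$.
Put
\[
P_j:=\prod_{i\in I_j}B_i\prod_{i\notin I_j}\theta A_i .
\]
For each $i$, the factor in $P_j$ is the one of $B_i$ and $\theta A_i$ that has strictly smaller valuation at $a_j$.
Hence the matrix $(P_k(a_j)/P_j(a_j))_{j,k}$ is the identity modulo $\mm$.
So the $P_j$ are linearly independent polynomials of degree at most $mD$.
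\end{proof}

We next describe what the Kochen operator detects in $C$.
Note that $\gamma(K)\subseteq\Oo$.
Hence $\gamma(r)$ is a well-defined element of $K(X)$ for every $r\in K(X)$, and $\deg\gamma(r)\le2q\deg r$.

\begin{definition}
Let $N\ge1$ and $x,y\in C^\times$.
We write $x\sim_Ny$ if $v(x/y-1)\ge N$. This is an equivalence relation.
We call $x$ \emph{$N$-rational} if $x\sim_Nc$ for some $c\in K^\times$.
A point $a\in C^n$ \emph{passes} $r\in K(X)$ if $r(a)$ and $\gamma(r(a))$ are defined and $\gamma(r(a))$ is integral.
\end{definition}

\begin{lemma}\label{digits}
Let $\mu\in K(X)^\times$, let $J\subseteq\R$ be an interval of length $M$, and let $N\ge1$ be an integer.
There are at most $(M+2)q^N$ rational functions of degree at most $\deg\mu$ with the following property.
If $a$ passes all of them and $v(\mu(a))\in J$, then $\mu(a)$ is $N$-rational.
\end{lemma}
\begin{proof}
We first show that if $x$ and $\gamma(x)$ are integral, then $x\in\Oo+\pi\Oo_C$.
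If $x^q-x$ were a unit, we would have $v(\gamma(x))\le-1$.
So $v(x^q-x)=1+v(\gamma(x))\ge1$, and $x$ has the same residue as some $z\in\Oo$.
Now $(x^q-x)-(z^q-z)$ is $x-z$ times a unit, and hence $v(x-z)\ge1$.

Take the functions $\pi^{-j}(\pi^{-i}\mu-z)$, where $i$ is the integer part of an element of $J$, $0\le j<N$, and $z$ runs over representatives of $\Oo/\pi^j\Oo$.
Let $i=\lfloor v(\mu(a))\rfloor$ and $x=\pi^{-i}\mu(a)$.
By the first paragraph and induction on $j$, we have $x\in\Oo+\pi^j\Oo_C$ for all $j\le N$.
Since $v(x)<1$, it follows that $x$ is an $N$-rational unit.
\end{proof}

\section{Rational points}
In this section, we show that a point at which suitable polynomials have nearly rational values can be replaced by a point of $K^n$.

Let $\A:=C\langle t\rangle$ be the ring of power series that converge on $\Oo_C$.
A series $\varphi\in\A$ is a unit if and only if $\varphi(0)\ne0$ and all its other coefficients have valuation greater than $v(\varphi(0))$.
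In that case, $\varphi(\tau)\sim_N\varphi(0)$ whenever $v(\tau)\ge N\ge1$.

We need two known estimates.

\begin{proposition}[{\cite[Proposition 1]{Ax70}}]\label{ax}
Let $x\in C$ and $\omega\in\R$.
If $v(\sigma x-x)\ge\omega$ for all $\sigma$ in the absolute Galois group of $\hat K$, then there is $b\in K$ with $v(x-b)\ge\omega-2e$.
\end{proposition}

Ax proves this for algebraic $x$, with $b\in\hat K$ and the constant $ep/(p-1)^2\le2e$.
The form above follows by density.

\begin{proposition}[{\cite{DR79}, \cite[Theorem 3]{DP92}; see \cite[Section 4]{BB11}}]\label{dwork}
Let $F\in C[t][T]$ be monic of degree $\nu\ge1$ in $T$, and suppose that its discriminant has no zero in $\Oo_C$.
Then every root of $F$ in $C[[t]]$ converges for $v(t)>e(\log_p\nu+1/(p-1))$.
\end{proposition}

\begin{corollary}\label{splitting}
Let $F\in\A[T]$ be monic of degree $\nu\ge1$, and suppose that its discriminant is a unit.
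If $v(\eta)\ge e(2+\log_p\nu)$, then $F(\eta t,T)=\prod_i(T-\alpha_i)$, where $\alpha_i\in\A$ and $\alpha_i-\alpha_j\in\A^\times$ for $i\ne j$.
\end{corollary}
\begin{proof}
Approximate $F$ in the Gauss norm by a monic $F_1\in C[t][T]$ of the same degree in $T$.
If $F_1$ is close enough, its discriminant is a unit of $\A$.
So $F_1$ has $\nu$ roots in $C[[t]]$, and $F_1(\eta t,T)$ has $\nu$ roots $\beta_i\in\A$ by Proposition~\ref{dwork}.
The norms of the $\beta_i$ are bounded in terms of $F$ alone.
The same holds for the inverses of their differences, since the product of the squared differences is the discriminant.
Hence, for $F_1$ close enough, Newton's iteration in $\A$ moves the $\beta_i$ to $\nu$ distinct roots of $F(\eta t,T)$.
Their differences divide the discriminant, so they are units.
\end{proof}

The following lemma plays the role of Thom's lemma.
The loss of precision in it does not depend on the degree.

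\begin{lemma}\label{thom}
Let $P\in K[T]$ have degree $\nu\ge1$, and let $N>3e$.
Suppose that $x\in C$ and that $P^{(j)}(x)$ is $N$-rational for $0\le j\le\nu$.
Then there are $\lambda\in C^\times$ and $\tau\in C$ such that $v(\tau)\ge N-3e$, $x+\lambda\tau\in K$, and $P^{(j)}(x+\lambda t)\in\A^\times$ for $0\le j\le\nu$.
\end{lemma}
\begin{proof}
Put $\omega:=\max_{j<\nu}\bigl(v(P^{(j)}(x))-v(P^{(j+1)}(x))\bigr)$, and choose $\lambda$ with $v(\lambda)=\omega+e$.
We have $v(i!)\le(i-1)e$ for $i\ge1$.
So the coefficient of $t^i$ in $P^{(j)}(x+\lambda t)$ has valuation at least $v(P^{(j)}(x))+e$, and this polynomial is a unit.

Let $\sigma$ be a Galois automorphism over $\hat K$ with $z:=\sigma x-x\ne0$, and put $b_j:=P^{(j)}(x)z^j$.
Since $P^{(j)}(x)$ is $N$-rational, we have $P^{(j)}(\sigma x)\sim_NP^{(j)}(x)$.
By Taylor's formula,
\[
v\Bigl(\sum_{i\ge1}b_{j+i}/i!\Bigr)\ge v(b_j)+N.
\]
We prove that $v(b_{j+1})\ge v(b_j)+N$ by descending induction on $j<\nu$.
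For $i\ge2$, the inductive hypothesis gives $v(b_{j+i}/i!)\ge v(b_{j+1})+(i-1)(N-e)$.
Hence the sum has the same valuation as $b_{j+1}$, which proves the claim.

Thus $v(\sigma x-x)\ge N+\omega$ for all $\sigma$.
By Proposition~\ref{ax}, there is $b\in K$ with $v(b-x)\ge N+\omega-2e$.
Take $\tau:=(b-x)/\lambda$.
\end{proof}

\begin{proposition}\label{rounding}
Let a finite list of nonzero polynomials in $K[X]$ be given.
Let $d_0\ge3$ be an integer greater than both their number and the sum of their degrees, and put
\[
D:=d_0^{4^n},\qquad\ell:=2+\lceil\log_pD\rceil,\qquad N:=(n+1)(3+n\ell)e.
\]
The list extends to nonzero polynomials $Q_1,\ldots,Q_s\in K[X]$ of degree at most $D$, with $s\le D^2$, that have the following property.
If $a\in C^n$ and every $Q_i(a)$ is $N$-rational, then there is $b\in K^n$ with $v(Q_i(b))=v(Q_i(a))$ for all $i$.
\end{proposition}
\begin{proof}
Write $\partial_k$ for $\partial/\partial X_k$.
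We define nonzero polynomials $G_k,F_k\in K[X_1,\ldots,X_k]$ for $k=n,\ldots,1$.
Let $G_n$ be $X_n$ times the product of the given polynomials.
Let $F_k$ be the squarefree part of the product of all nonzero derivatives $\partial_k^jG_k$ with $j\ge0$.
For $k\ge2$, put
\[
G_{k-1}:=X_{k-1}\Res_{X_k}(F_k,\partial_kF_k).
\]
If $\deg G_k\le d'$, then $\deg F_k\le d'^2$ and $\deg G_{k-1}\le1+d'^2(d'^2-1)\le d'^4$.
Hence all $G_k$ and $F_k$ have degree at most $D$.
Let the $Q_i$ be the given polynomials together with all nonzero $\partial_k^jG_k$.
Then $s\le d_0+n(D+1)\le D^2$.

Put $\eta:=p^\ell$. We first prove a lifting property.
Let $k\ge2$, let $\varphi\in\A^{k-1}$ satisfy $G_{k-1}(\varphi)\in\A^\times$, and let $x\in C$ satisfy $F_k(\varphi(0),x)\ne0$.
We claim that there is $\psi\in\A$ with $\psi(0)=x$ and
\begin{equation}\label{lift}
F_k(\varphi(\eta t),\psi(t))\in\A^\times.
\end{equation}
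The leading coefficient and the discriminant of $F_k$ in $X_k$ divide $G_{k-1}$.
By Corollary~\ref{splitting}, $F_k(\varphi(\eta t),T)$ is therefore a unit times $\prod_i(T-\alpha_i)$, where the differences of the $\alpha_i$ are units.
Number the roots so that $v(x-\alpha_1(0))$ is maximal, and put $\psi:=x+\alpha_1-\alpha_1(0)$.
Then $\psi-\alpha_1$ is a nonzero constant.
For $i\ne1$, the nonconstant coefficients of $\psi-\alpha_i$ are those of the unit $\alpha_1-\alpha_i$.
Their valuations are greater than $v(\alpha_1(0)-\alpha_i(0))$, which is at least $v(x-\alpha_i(0))$.
So $\psi-\alpha_i$ is a unit, and \eqref{lift} follows.

Put $N_k:=N-k(3+n\ell)e$, so that $N_k>3e$ for $0\le k\le n$.
We construct points $a^{(k)}\in C^n$ whose first $k$ coordinates lie in $K$ and which satisfy $Q_i(a^{(k)})\sim_{N_k}Q_i(a)$ for all $i$.
Start with $a^{(0)}:=a$.
Given $x=a^{(k-1)}$, apply Lemma~\ref{thom} to $G_k(x_1,\ldots,x_{k-1},T)$ at $x_k$ with precision $N_{k-1}$.
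This polynomial has degree $\deg_{X_k}G_k\ge1$, because no $Q_i$ vanishes at $x$.
We obtain $\lambda$ and $\tau$ such that all nonzero $\partial_k^jG_k$ are units along $(x_1,\ldots,x_{k-1},x_k+\lambda t)$.

Now apply \eqref{lift} to the coordinates $x_{k+1},\ldots,x_n$ in turn.
This is possible because every nonzero $\partial_m^jG_m$, and in particular $G_m$, divides a power of $F_m$.
The result is a tuple
\[
\varphi=(x_1,\ldots,x_{k-1},x_k+\lambda\eta^{n-k}t,\ldots)\in\A^n
\]
such that $\varphi(0)=x$ and every $Q_i(\varphi)$ is a unit.
Since $v(\tau/\eta^{n-k})\ge N_k$, we can take $a^{(k)}:=\varphi(\tau/\eta^{n-k})$.
Finally, put $b:=a^{(n)}$.
\end{proof}

For later use, note that the precision in Proposition~\ref{rounding} satisfies
\begin{equation}\label{precision}
N\le q^N\le(p^3D)^{\delta(n+1)^2}.
\end{equation}

\section{Test functions}
In this section, we construct the arguments of the Kochen operator.
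Lemma~\ref{digits} applies only to a function whose valuation lies in a known interval, and the valuations of the $Q_i(a)$ are unbounded.
We therefore test only certain monomials in the $Q_i$, and we correct the remaining directions by moving the point.

Fix integers $D\ge2$ and $N\ge1$, and nonzero $Q_1,\ldots,Q_s\in K[X]$ of degree at most $D$ with $s\le D^2$.
Let $U\subseteq C^n$ be the set where no $Q_i$ vanishes, and write $Q=(Q_1,\ldots,Q_s)$.
A \emph{monomial} is an expression $cY^\chi$ with $c\in K^\times$ and $\chi\in\Z^s$.
Its \emph{length} is $|\chi|:=\sum_i|\chi_i|$.
Put
\[
E:=D^n,\qquad L:=2E,\qquad\kappa:=(DL)^n,\qquad M:=EN+nL\kappa.
\]

The following lemma is the key to moving the point.
We obtain the new point from a linear form that imitates evaluation, as in the method of designs in proof complexity \cite{Bus98}.

\begin{lemma}\label{moving}
There is a set $\M$ of $D^{O(n^3)}$ monomials of length at most $L$ with the following property.
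Let $a\in U$, $y=Q(a)$, and $z\in(C^\times)^s$.
Suppose that $v(\lambda(z)-\lambda(y))\ge EN$ for every $\lambda\in\M$ with $\lambda(y)\in\Oo_C$.
Then there is $a'\in U$ with $Q_i(a')\sim_Nz_i$ for all $i$.
\end{lemma}
\begin{proof}
For $0\le k\le E$, let $W_k\subseteq K[X]$ be spanned by the $Q^\alpha$ with $\alpha\in\N^s$ and $|\alpha|\le k$.
Its dimension is at most $w:=(DE+1)^n$.
A \emph{frame} is a sequence $S=(S_0,\ldots,S_E)$, where $S_k$ is a set of such exponents and $(Q^\beta)_{\beta\in S_k}$ is a basis of $W_k$.
Let $k<E$ and $\alpha\in S_k$, and let $\epsilon\in\N^s$ have length at most one.
There is a unique relation
\begin{equation}\label{border}
Q^{\alpha+\epsilon}=\sum_{\beta\in S_{k+1}}c_\beta Q^\beta,\qquad c_\beta\in K.
\end{equation}
The \emph{monomials of $S$} are the nonzero terms $\lambda_\beta:=c_\beta Y^{\beta-\alpha-\epsilon}$ that arise from these relations.
There are at most $E(s+1)w^2$ of them, and they have length at most $L$.

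We first select a short list of frames.
Let $\Delta_k(S)$ be the determinant of $(Q^\beta)_{\beta\in S_k}$ in a fixed basis of $W_k$, and put
\[
m_S:=\prod_{k=0}^E\Bigl(\Delta_k(S)\prod_{\beta\in S_k}Q^{-\beta}\Bigr)\in K(X).
\]
It is defined up to sign.
If $c_\beta\ne0$ in \eqref{border}, then replacing $\beta$ by $\alpha+\epsilon$ in $S_{k+1}$ gives a frame $S'$ with $m_{S'}=\pm\lambda_\beta(Q)m_S$.
Hence, if $S$ minimizes $v(m_S(a))$, all monomials of $S$ are integral at $Q(a)$.
Every $(Q_1\cdots Q_s)^{E^2w}m_S$ is a polynomial of degree at most $sDE^2w$.
So the $\Oo$-module generated by the $m_S$ is free of rank at most $(sDE^2w+1)^n$.
By Nakayama's lemma, it has a basis that consists of some of the $m_S$.
For every $a\in U$, the minimum of $v(m_S(a))$ is attained on this basis.
Let $\M$ consist of the monomials of the frames in the basis.

Now let $a,y,z$ be as in the statement, and choose a minimizing frame $S$ in the basis.
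Call a polynomial \emph{$k$-good} if it has the form $\sum_{\beta\in S_k}\theta_\beta Q^\beta/z^\beta$ with $\theta_\beta\in\Oo_C$ and $\sum_\beta\theta_\beta\in1+\pi^{EN}\Oo_C$.
Relation \eqref{border} gives
\[
Q^{\alpha+\epsilon}/z^{\alpha+\epsilon}=\sum_\beta\lambda_\beta(z)\,Q^\beta/z^\beta
\qquad\text{and}\qquad
\sum_\beta\lambda_\beta(y)=1,
\]
where the second equality is obtained by evaluating at $a$.
By the hypothesis on $z$, the left side of the first equality is $(k+1)$-good.
So the product of a $k$-good polynomial and $Q^\epsilon/z^\epsilon$ is $(k+1)$-good.
Since $1$ is $0$-good, every $Q^\alpha/z^\alpha$ with $\alpha\in\N^s$ and $|\alpha|\le E$ is $E$-good.

Define a linear form $\Phi$ on the $C$-span of $W_E$ by $\Phi(Q^\beta)=z^\beta$ for $\beta\in S_E$.
Then $\Phi(Q^\alpha/z^\alpha)\in1+\pi^{EN}\Oo_C$ for $|\alpha|\le E$.
Put $u_i:=\pi^{-N}(Q_i/z_i-1)$.
The binomial expansion shows that $\Phi(u^\alpha)\in\Oo_C$ for $0<|\alpha|\le E$, and $\Phi(1)$ is a unit.
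Hence there is no identity $1=H(u)$ with $H\in\mm[Y]$ of degree at most $E$.
By Lemma~\ref{certificate}-(2), $u$ has an integral point $a'$, and this point is as required.
\end{proof}

We add all the monomials $Y_i/Y_j$ to $\M$. Lemma~\ref{moving} remains true.

\begin{definition}
The \emph{type} of $a\in U$ is the partition of $\M$ into $\M_-$, $\M_0$, and $\M_+$, according as $v(\lambda(Q(a)))$ is less than $-M$, lies in $[-M,M]$, or is greater than $M$.
Given a type, let $\Lambda\subseteq\Z^s$ be the saturation of the subgroup generated by the exponents of the monomials in $\M_0$.
Let $\Lambda^\perp\subseteq\Z^s$ be its orthogonal lattice, and put
\[
\T:=\{t\in(C^\times)^s:t^\chi=1\text{ for all }\chi\in\Lambda\}.
\]
\end{definition}

Lemma~\ref{patterns}, applied to the functions $\pi^M\lambda(Q)^{\pm1}$, shows that only $D^{O(n^4)}$ types occur.
From now on, we consider only types that occur.

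\begin{corollary}\label{torus}
Let $a\in U$ and $t\in\T$.
If $v(\lambda(tQ(a)))\ge EN$ for all $\lambda\in\M_+$, then there is $a'\in U$ with $Q_i(a')\sim_Nt_iQ_i(a)$ for all $i$.
\end{corollary}
\begin{proof}
Take $z=tQ(a)$ in Lemma~\ref{moving}.
The monomials in $\M_0$ have the same value at $Q(a)$ and $z$.
Those in $\M_+$ have valuation at least $EN$ at both.
\end{proof}

Although $s$ is large, the lattice $\Lambda^\perp$ has small rank and contains short vectors.

\begin{lemma}\label{lattice}
The rank $\rho$ of $\Lambda^\perp$ is at most $n$.
The lattice contains $\rho$ linearly independent vectors whose entries have absolute value at most $\kappa$.
\end{lemma}
\begin{proof}
Let $a$ have the given type, and let $\overline\T\subseteq(\Fb^{\times})^s$ be the $\rho$-dimensional torus defined by $\Lambda$.
Each of its points lifts to some $t\in\T$ with unit coordinates, and Corollary~\ref{torus} applies to $t$.
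Hence $\overline\T$ lies in the set $Z$ that Lemma~\ref{certificate}-(1) gives for $u_i=Q_i/Q_i(a)$.
In particular, $\rho\le n$.

The equations $Y^\chi=1$, for the exponents $\chi$ in $\M_0$, define a finite union of cosets of $\overline\T$.
So the closure of $\overline\T$ is an irreducible component of the intersection of $Z$ with hypersurfaces of degree at most $L$.
Such an intersection has degree at most $L^{\dim Z}\deg Z\le\kappa$ by the B\'ezout inequality \cite[Proposition 2.3]{HS80}.

Let $\epsilon_1,\ldots,\epsilon_s$ be the images of the standard basis in $\Z^s/\Lambda\cong\Z^\rho$.
If $\det(\epsilon_{i_1},\ldots,\epsilon_{i_\rho})$ is nonzero, its absolute value is the degree of the projection of $\overline\T$ to the coordinates $i_1,\ldots,i_\rho$.
Hence all these determinants have absolute value at most $\kappa$.
Fix one that is nonzero.
For $1\le j\le\rho$, let $\xi^{(j)}_i$ be the determinant obtained by replacing $\epsilon_{i_j}$ with $\epsilon_i$.
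The vectors $\xi^{(j)}$ lie in $\Lambda^\perp$, and the coordinates $i_1,\ldots,i_\rho$ show that they are independent.
\end{proof}

\begin{proposition}\label{tests}
There is a set $\mathcal R\subseteq K(X)$ of at most $Nq^ND^{O(n^4)}$ functions of degree at most $sLD$ with the following property.
If $a\in U$ passes every $r\in\mathcal R$, then there is $a'\in U$ such that
\begin{enumerate}
\item every $Q_i(a')$ is $N$-rational, and
\item $Q_i(a')/Q_j(a')$ is integral whenever $Q_i(a)/Q_j(a)$ is integral.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix a type, and choose monomials $c_iY^{\mu_i}\in\M_0$ whose exponents form a basis of $\Lambda\otimes\Q$.
By triangular reduction, $\Lambda$ has a basis of vectors $\chi_j=\sum_i\theta_{ij}\mu_i$ with $0\le\theta_{ij}\le1$.
These vectors have length at most $sL$.
For every $a$ of this type, $v(Q(a)^{\chi_j})$ is within $sM$ of the constant $-\sum_i\theta_{ij}v(c_i)$.
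Apply Lemma~\ref{digits} to $Q^{\chi_j}$ and this interval.
Let $\mathcal R$ consist of the resulting functions, for all $j$ and all types.
The bounds on the size and the degrees follow.

Let $a\in U$ pass these functions, and put $y:=Q(a)$.
Then every $y^{\chi_j}$ is $N$-rational.
Since $\Lambda$ is a direct summand of $\Z^s$, there are $z\in(K^\times)^s$ and $\zeta\in(1+\pi^N\Oo_C)^s$ such that $y^\chi=z^\chi\zeta^\chi$ for all $\chi\in\Lambda$.
So $t:=z\zeta/y$ lies in $\T$, and $(v(t_i))_i\in\Lambda^\perp\otimes\R$.
We may multiply $z$ by $(\pi^{\xi_i})_i$ for any $\xi\in\Lambda^\perp$.
By Lemma~\ref{lattice}, we can thus arrange that $|v(t_i)|\le n\kappa$ for all $i$.

For $\lambda\in\M_+$, we now have $v(\lambda(ty))>M-nL\kappa=EN$.
Corollary~\ref{torus} gives $a'$ with $Q_i(a')\sim_Nt_iy_i\sim_Nz_i$, which proves (1).
If $Y_i/Y_j$ is integral at $y$, then it belongs to $\M_0$ or $\M_+$.
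In both cases it is integral at $ty$, which proves (2).
\end{proof}

\section{Kochen's theorem}
In this section, we prove the degree bound.
We first treat systems of integrality conditions that have no solution.

\begin{proposition}\label{infeasible}
Let $h_0,\ldots,h_m\in K(X)^\times$ have degree at most $d\ge1$.
Suppose that there is no $b\in K^n$ at which they are all defined, nonzero, and integral.
Then there are $r_1,\ldots,r_l\in K(X)$ and a polynomial $H$ over $\Oo$ such that
\[
1=\pi H(h_0,\ldots,h_m,\gamma(r_1),\ldots,\gamma(r_l)),
\]
where $l$, $\deg r_i$, and $\deg H$ are at most $(p(m+1)d)^{O(\delta n^54^n)}$.
\end{proposition}
\begin{proof}
Apply Proposition~\ref{rounding} to the numerators and denominators of the $h_j$, with $d_0=2(m+1)d+1$.
This gives $D$, $N$, and $Q_1,\ldots,Q_s$.
Let $r_1,\ldots,r_l$ be the functions that Proposition~\ref{tests} gives for these data, and put $u:=(h_0,\ldots,h_m,\gamma(r_1),\ldots,\gamma(r_l))$.

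Suppose that $u$ has an integral point.
The integral points form an open set, so we can choose one, say $a$, that lies in $U$ and at which all $r_i(a)$ and $\gamma(r_i(a))$ are defined.
Then $a$ passes every $r_i$.
Propositions~\ref{tests} and~\ref{rounding} give first $a'\in U$ and then $b\in K^n$ at which all $h_j$ are defined, nonzero, and integral.
This contradicts the hypothesis.

By \eqref{precision}, the number $l$ and the degrees of the $r_i$ are at most $(pD)^{O(\delta n^4)}$.
The joint degree of $u$ is at most $(m+1)d+2qlsLD$, which has a bound of the same form.
Lemma~\ref{certificate}-(3) gives $H$ of degree at most $(pD)^{O(\delta n^5)}$.
Finally, $D=d_0^{4^n}$.
\end{proof}

We will take $h_0=1/(\pi f)$.
The next lemma then solves the resulting identity for $f$.
It is a quantitative substitute for Roquette's theorem \cite{Roq71} that the Kochen ring is integrally closed.

\begin{lemma}\label{solve}
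Let $f\in K(X)^\times$, and let $u$ be a tuple in $K(X)$ that contains $\gamma(\pi f)$.
Suppose that $1=\pi H_0(1/(\pi f),u)$ for a polynomial $H_0$ over $\Oo$ of degree at most $E\ge1$.
Then $(1+\pi H(u))f=G(u)$ for some polynomials $G,H$ over $\Oo$ of degree at most $3qE^3$.
\end{lemma}
\begin{proof}
Let $R_j$ be the $\Oo$-span of the monomials in $u$ of degree at most $j$, and put $y:=\pi f$.
Multiplying the hypothesis by $y^E$ gives
\begin{equation}\label{monic}
\alpha y^E=\pi\sum_{j<E}a_jy^j,\qquad\alpha\in1+\pi R_E,\quad a_j\in R_E.
\end{equation}
The definition of $\gamma$ gives $f(1-y^{q-1})=\gamma(y)(1-(y^q-y)^2)$.
Multiply this by $\alpha\sum_{i<E}y^{(q-1)i}$.
The left side becomes $\alpha f-\alpha fy^{(q-1)E}$, and by \eqref{monic},
\[
\alpha fy^{(q-1)E}=y^{(q-2)E+1}\sum_{j<E}a_jy^j.
\]
Hence $\alpha f=\Psi(y)$, where $\Psi$ has degree at most $k:=2qE$ and coefficients in $R_{E+1}$.

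For $1\le i\le E$, multiply this equality by $\alpha^ky^{i-1}$, and use \eqref{monic} at most $k$ times to lower the degree in $y$ to at most $E$.
Since $y^j=\pi fy^{j-1}$, we obtain
\[
\alpha^{k+1}fy^{i-1}=b_{i0}+\pi\sum_{j=1}^Eb_{ij}\,fy^{j-1},\qquad b_{ij}\in R_{(k+1)E+1}.
\]
This is a linear system in $f,fy,\ldots,fy^{E-1}$.
Its determinant lies in $1+\pi R_{E'}$, where $E':=E((k+1)E+1)\le3qE^3$.
By Cramer's rule, the product of this determinant and $f$ lies in $R_{E'}$.
\end{proof}

The main theorem now follows.

\begin{theorem}[Kochen's theorem with degree bounds]\label{main}
There is an absolute constant $c$ with the following property.
Let $m\ge0$, and let $f,h_1,\ldots,h_m\in K(X)$ have degree at most $d\ge1$.
Let $S$ be the set of points of $K^n$ at which $h_1,\ldots,h_m$ are defined and integral.
Suppose that $f$ is integral at every point of $S$ where it is defined.
Then there are $r_1,\ldots,r_l\in K(X)$ and polynomials $G,H$ over $\Oo$ such that
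\[
(1+\pi H(u))\,f=G(u),\qquad u=(h_1,\ldots,h_m,\gamma(r_1),\ldots,\gamma(r_l)),
\]
where $l$, $\deg r_i$, $\deg G$, and $\deg H$ are at most
\[
(p(m+1)d)^{c\,\delta\,5^n}.
\]
If $S\ne\emptyset$, and in particular if $m=0$, then $1+\pi H(u)\ne0$.
\end{theorem}
\begin{proof}
We may assume that $f$ and all $h_j$ are nonzero.
Put $h_0:=1/(\pi f)$.
At a point of $S$ where $h_0$ is defined and nonzero, we have $v(f)\ge0$, and so $h_0$ is not integral.
Hence Proposition~\ref{infeasible} applies to $h_0,\ldots,h_m$.
Add $\pi f$ to the list of the $r_i$, and apply Lemma~\ref{solve}.
The bound follows from $q\le p^\delta$ and $n^54^n=O(5^n)$.

If $S$ is nonempty, then it is open and contains a point $b$ at which all $r_i$ are defined.
There $u(b)$ is integral, and $1+\pi H(u(b))$ is a unit.
\end{proof}

\begin{corollary}\label{closed}
Theorem~\ref{main} holds, with the same constant, over every $p$-adically closed field of finite $p$-rank $\delta$.
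Here $\pi$ is any element of least positive valuation.
\end{corollary}
\begin{proof}
Such a field is elementarily equivalent, as a valued field, to an extension of $\Q_p$ of degree $\delta$ (see \cite[Theorem 5.1]{PR84}).
For fixed $n$, $m$, and $d$, the theorem is a first-order sentence, in which we quantify over $\pi$ and over the coefficients.
\end{proof}

\begin{remark}
The double exponential comes only from the iterated resultants in Proposition~\ref{rounding}.
We do not know whether a singly exponential bound holds.
We also give no bound on the heights of the coefficients in the representation.
\end{remark}

\section{The $p$-adic Nullstellensatz}
In this section, we prove an effective form of the Nullstellensatz of Jarden and Roquette \cite{JR80} for affine space.

The additional ingredient is a {\L}ojasiewicz inequality whose exponent does not depend on the coefficients.

\begin{lemma}\label{lojasiewicz}
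Let $\psi,h\in K(X)^\times$ have degree at most $d\ge1$, and let $\Omega\subseteq K^n$ be the set where both are defined and nonzero.
Suppose that $v(\psi)$ is bounded below on $\Omega$.
Suppose also that $v(h)$ is bounded above on every subset of $\Omega$ on which $v(\psi)$ is bounded above.
Then $v(h)-\nu v(\psi)$ is bounded above on $\Omega$ for some positive integer $\nu\le(2d)^{O(n^34^n)}$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{rounding} to the numerators and denominators of $\psi$ and $h$, with $d_0=4d+1$.
We use the notation of Section 4 for the resulting $D$, $N$, and $Q$.
Put $\nu_0:=n\kappa\cdot n!\,(L\kappa)^n$ and $\nu:=2\nu_0$, so that $\nu\le D^{O(n^3)}$.
Valuations are locally constant on $\Omega$, and there are finitely many types.
So it suffices to treat the points $b\in U\cap K^n$ of one type.

For these points, the vector $\omega=(v(Q_i(b)))_i$ lies in the polyhedron $\Pi\subseteq\R^s$ defined by
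\[
|v(c)+\langle\chi,\omega\rangle|\le M\quad(cY^\chi\in\M_0),\qquad
v(c)+\langle\chi,\omega\rangle\ge M\quad(cY^\chi\in\M_+).
\]
Its recession cone $\Gamma$ consists of the $\xi\in\Lambda^\perp\otimes\R$ with $\langle\chi,\xi\rangle\ge0$ for all exponents $\chi$ in $\M_+$.
We have $v(\psi(b))=\psi^*(\omega)$ and $v(h(b))=h^*(\omega)$, where each of the linear forms $\psi^*$ and $h^*$ is a difference of two coordinates.

Fix one such $b$, and let $\xi\in\Gamma\cap\Z^s$ and $k\in\N$.
Corollary~\ref{torus} applies to $t=(\pi^{k\xi_i})_i$ and gives a point at which all $Q_i$ are $N$-rational.
Proposition~\ref{rounding} then gives $b_k\in\Omega$ with $(v(Q_i(b_k)))_i=\omega+k\xi$.
Letting $k$ grow, we see that $\psi^*(\xi)\ge0$, and that $h^*(\xi)\le0$ if $\psi^*(\xi)=0$.

Use the vectors of Lemma~\ref{lattice} as a basis of $\Lambda^\perp\otimes\R$.
In this basis, $\Gamma$ is defined by inequalities in at most $n$ variables whose coefficients are integers of absolute value at most $L\kappa$.
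Cut $\Gamma$ by the orthants and apply Cramer's rule.
This shows that $\Gamma$ is generated by vectors $\xi\in\Z^s$ with $|\xi_i|\le\nu_0$ for all $i$.
Each of these satisfies $h^*(\xi)\le\nu\psi^*(\xi)$, since $h^*(\xi)\le2\nu_0$ and $\psi^*(\xi)$ is a nonnegative integer.
Thus $h^*-\nu\psi^*$ is nonpositive on $\Gamma$, and so it is bounded above on $\Pi$.
\end{proof}

\begin{theorem}\label{nullstellensatz}
There is an absolute constant $c$ with the following property.
Let $m\ge1$, and let $f_1,\ldots,f_m,g\in K[X]$ have degree at most $d\ge1$.
Suppose that $g$ vanishes at every common zero of $f_1,\ldots,f_m$ in $\hat K^n$.
Then
\[
g^\nu=\frac{G(\gamma(r_1),\ldots,\gamma(r_l))}{1+\pi H(\gamma(r_1),\ldots,\gamma(r_l))}\sum_{i=1}^mA_if_i
\]
for some $\nu\ge1$, $r_j\in K(X)$, $A_i\in K[X]$, and polynomials $G,H$ over $\Oo$.
The numbers $\nu$ and $l$ and the degrees of $r_j$, $A_i$, $G$, and $H$ are at most $(pmd)^{c\,\delta\,17^n}$.
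\end{theorem}
\begin{proof}
We may assume that $g\ne0$. Put
\[
h:=\sum_{i=1}^m\pi^{i-1}f_i^m,\qquad\theta:=1+\sum_{i=1}^n\pi^iX_i^{n+1},\qquad\psi:=g/\theta^{d+1}.
\]
At a point $b\in\hat K^n$, the nonzero terms of each of the two sums have distinct valuations.
Hence the zeros of $h$ in $\hat K^n$ are the common zeros of the $f_i$, and $h\ne0$.
Also $v(\theta(b))\le\mu(b)$, where $\mu(b):=\min(0,v(b_1),\ldots,v(b_n))$.

It follows that $v(\psi(b))\ge c_g-\mu(b)$, where $c_g$ is the least valuation of a coefficient of $g$.
So $v(\psi)$ is bounded below, and each set $\{b\in\hat K^n:v(\psi(b))\le j\}$ is compact.
On such a set $g$ has no zero.
Hence $h$ has no zero there, and $v(h)$ is bounded above there.

By Lemma~\ref{lojasiewicz}, there are $\nu\le(2md)^{O(n^44^n)}$ and $j\in\Z$ such that $\pi^j\psi^\nu/h$ is integral on a dense subset of $K^n$.
By continuity, it is integral wherever it is defined.
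Its degree is at most $(2md)^{O(n^44^n)}$.
Apply Theorem~\ref{main} to this function with no side conditions, and put
\[
A_i:=\pi^{i-1-j}\theta^{(d+1)\nu}f_i^{m-1}.
\]
This gives the identity.
The proof of Theorem~\ref{main} has the exponent $O(\delta n^54^n)$, so all the quantities are at most $(pmd)^{O(\delta n^916^n)}$.
\end{proof}

The argument of Corollary~\ref{closed} extends Theorem~\ref{nullstellensatz} to all $p$-adically closed fields of finite $p$-rank, with the zeros taken in the field itself.

\end{document}
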